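# Genus one curves and cyclic algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that every symbol algebra is split by a curve of genus one, and that in characteristic $p$ the same holds for every Brauer class of $p$-power order. This answers the question of Clark and Saltman for these classes. The main tool is a symbol which is unramified on the members of a pencil of plane cubics. The last section answers the question for all Brauer classes over global function fields.

A curve *splits* a central simple algebra if its function field does, that is, if it maps to the Severi–Brauer variety of the algebra. Clark and Saltman asked whether there is always such a curve of genus one. This is so in degree at most 5 [Sw, J–H], in degree 6 by unpublished work of Auel, and over number fields [A–A–S]. It fails for tensor products of many symbol algebras [R–S].

For cyclic algebras the question has remained open, with evidence for a positive answer; see the introduction of [A–A–S]. As Artin observed, the Severi–Brauer variety of a cyclic algebra of degree $n$ contains a twisted $n$-gon. This curve can be smoothed over a large field, such as a field of Laurent series, but that gives nothing over $\mathbf Q(\zeta_n)(a,b)$. The other known result in arbitrary degree uses level structures.

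**Proposition** (Antieau–Auel) [A–A, Theorem C]. *If $E$ is an elliptic curve over $k$ with $E[n]\cong \mathbf Z/n\times\mu_n$, then every cyclic class of degree $n$ over $k$ is split by a torsor under $E$.*

For $n\ge7$ prime to the characteristic, the hypothesis asks for a non-cuspidal point on a modular curve of genus at least three.

One can dispense with level structures by letting the elliptic curve depend on the algebra. Consider the pencil of cubics
$$x+y+z=s,\qquad xyz=-1 .$$
Each point $(x,y)=(a,b)$ of the torus lies on one member. On that member the symbol algebra $(x,y)$ is unramified, also at the three points at infinity. It therefore determines a torsor, and this torsor splits $(a,b)$.

To state the result I call a genus one curve in a Severi–Brauer variety of dimension $n-1$ an *elliptic normal curve* if over the algebraic closure it is embedded by a complete linear system of degree $n$. Throughout I write $n=qm$, where $q=1$ in characteristic zero, and $q$ is the largest power of $p$ dividing $n$ in characteristic $p$.

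**Theorem.** *Let $A$ be a cyclic algebra of degree $n=qm\ge3$ over a field $k$, and let $\zeta$ be a primitive $m$-th root of unity. Suppose that*

*(a) $\zeta\in k$, or*

*(b) $m$ is odd and $\zeta+\zeta^{-1}\in k$.*

*Then the Severi–Brauer variety of $A$ contains an elliptic normal curve defined over $k$, and the Hilbert scheme of these curves is unirational over $k$.*

This covers all symbol algebras. It also covers all Brauer classes of $p$-power order in characteristic $p$, where the splitting was known for fields containing $\overline{\mathbf F}_p$ and for cyclic algebras of degree $p$ [A–A]. Over global function fields I obtain an elliptic normal curve for every algebra of degree at least 3, with no condition on roots of unity. Over a general field I cannot remove this condition, so the question for arbitrary cyclic algebras stays open, already in degree 7.

Symbols without ramification on such pencils are familiar from the study of Mahler measures [RV]. The relation between Brauer classes on an elliptic curve and the classes split by its torsors goes back to Lichtenbaum [Li]; see also [C–K]. Huybrechts and Mattei used a relation of this kind to split unramified classes by torsors under Jacobians [H–M].

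The first Section collects three ways of producing divisor classes on torsors. The second treats the pencil and the third the algebras of $p$-power degree. These are combined in the fourth Section, and the fifth is devoted to global function fields.

## 1. Torsors under elliptic curves

**(1.1)** Curves are smooth, projective and geometrically connected, and cohomology is flat cohomology. For $\chi\in H^1(k,\mathbf Q/\mathbf Z)$ and $b\in k^*$ let $(\chi,b)\in\operatorname{Br}(k)$ be the usual bilinear pairing. A class is *cyclic of degree $n$* if it has this form with $n\chi=0$.

For a curve $C$ and a $k$-scheme $S$ the Leray spectral sequence gives an exact sequence, natural in $C$ and $S$:
$$\operatorname{Pic}(C\times S)\longrightarrow \mathbf{Pic}_C(S)\overset{\partial}{\longrightarrow}\operatorname{Br}(S)\longrightarrow\operatorname{Br}(C\times S).\tag{1}$$
A point $\lambda\in\mathbf{Pic}_C(k)$ is a Galois invariant divisor class, and $C$ splits $\partial\lambda$. One has $\partial\lambda=0$ if $\lambda$ is the class of a divisor defined over $k$, which is always the case if $C(k)\neq\emptyset$.

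If $C$ has genus one and $\lambda$ has degree $n\ge3$, then $\lambda$ embeds $C$ as an elliptic normal curve in a Severi–Brauer variety of dimension $n-1$. I choose the sign of $\partial$ so that this variety has class $\partial\lambda$.

*Definition.* An elliptic curve $E$ *realises* $\alpha\in\operatorname{Br}(k)$ *in degree* $n$ if there are an $E$-torsor $C$ and a class $\lambda\in\mathbf{Pic}_C(k)$ of degree $n$ with $\partial\lambda=\alpha$.

This property is preserved by extension of the base field. In characteristic $p$ the Frobenius endomorphism of $k$ acts on $\operatorname{Br}(k)$ as multiplication by $p$. So if $E$ realises $\alpha$, then the Frobenius twist $E^{(q)}$ realises $q\alpha$ in the same degree.

**(1.2) Lemma.** *Let $q$ and $m$ be coprime. If $E$ realises $m\alpha$ in degree $q$ and $q\alpha$ in degree $m$, then it realises $\alpha$ in degree $qm$.*

*Proof.* Let $(C_1,\lambda_1)$ and $(C_2,\lambda_2)$ be the given pairs. In $H^1(k,E)$ one has $q[C_1]=m[C_2]=0$. Choose integers with $im+jq=1$ and put $[C]=i[C_1]+j[C_2]$. Then $m[C]=[C_1]$ and $q[C]=[C_2]$, so there are morphisms $f_1\colon C\to C_1$ of degree $m^2$ and $f_2\colon C\to C_2$ of degree $q^2$. The class $\lambda=if_1^*\lambda_1+jf_2^*\lambda_2$ has degree $im^2q+jq^2m=qm$, and $\partial\lambda=im\alpha+jq\alpha=\alpha$. ∎

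**(1.3)** Let $O$ be the origin of $E$. Over the separable closure $E$ has trivial Brauer group. The Hochschild–Serre spectral sequence therefore gives an isomorphism
$$\{\beta\in\operatorname{Br}(E)\mid \beta(O)=0\}\cong H^1(k,E),$$
compatible with field extensions. I denote the torsor belonging to $\beta$ by $C_\beta$. It has a point over an extension $K$ if and only if $\beta_K=0$.

**Lemma.** *If $C_\beta$ carries a divisor of degree $n$, then $E$ realises $\beta(P)$ in degree $n$ for every $P\in E(k)$.*

*Proof.* The torsor $C=C_\beta$ has a point over $k(C)$, so the pull-back of $\beta$ to $C\times E$ vanishes at the generic point. As this surface is regular, the pull-back is zero. By (1) with $S=E$ there is a morphism $\Lambda\colon E\to\mathbf{Pic}_C$ with $\partial\Lambda=\beta$. The class $\Lambda(P)-\Lambda(O)$ has degree zero, and $\partial$ maps it to $\beta(P)-\beta(O)=\beta(P)$. Now add the given divisor. ∎

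**(1.4)** Let $\mathcal L$ be a line bundle of degree $n$ on $E$. Its theta group $\Theta$ is a central extension of $E[n]$ by $\mathbf G_m$, with the Weil pairing as commutator. Twisting by $\xi\in H^1(k,E[n])$ produces a pair $(C,\lambda)$ of degree $n$. Up to sign $\partial\lambda$ is the image $\operatorname{Ob}(\xi)$ of $\xi$ under the connecting map of $\Theta$, and
$$\operatorname{Ob}(\xi+\eta)=\operatorname{Ob}(\xi)+\operatorname{Ob}(\eta)\pm\xi\cup\eta .$$
For these facts see [ON], [Za] and, in flat cohomology, [A–A, §2]. If $n$ is invertible in $k$, every pair of degree $n$ arises in this way.

The next lemma is the Proposition of Antieau and Auel for twisted level structures.

**Lemma.** *Suppose that $E[n]=\Gamma\times\Gamma'$, with $\Gamma'$ étale and geometrically cyclic of order $n$. Then the Weil pairing makes $\Gamma$ the Cartier dual of $\Gamma'$, and $E$ realises in degree $n$ every cup product $\xi\cup\eta$ with $\xi\in H^1(k,\Gamma)$ and $\eta\in H^1(k,\Gamma')$.*

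*Proof.* Let $\mathcal L$ be the pull-back of the line bundle of the origin under $E\to E/\Gamma$. Then $\Theta$ splits over $\Gamma$, so $\Gamma$ is isotropic and $\operatorname{Ob}$ vanishes on $H^1(k,\Gamma)$. The cyclic group $\Gamma'$ is isotropic too, which gives the duality.

The restriction of $\Theta$ to $\Gamma'$ is commutative and defines a class $c\in\operatorname{Ext}^1(\Gamma',\mathbf G_m)=H^1(k,\Gamma)$. Therefore $\operatorname{Ob}(\xi+\eta)=(\pm c\pm\xi)\cup\eta$, and here $\xi$ and $\eta$ are arbitrary. ∎

## 2. The pencil

**(2.1)** Let $E_s$ be the plane cubic with affine equation $xy(x+y)-sxy=1$. With $z=-1/(xy)$ the equation reads $x+y+z=s$. The curve is smooth if $s^3+27\ne0$. It has three points at infinity. In each of them one of the functions $x,y,z$ vanishes and the quotient of the other two has the value $-1$.

I take as origin $O$ the point where $z$ vanishes. The substitution $X=-xy$, $Y=-x^2y$ gives
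$$Y^2-sXY+Y=X^3,\qquad j(E_s)=-\frac{s^3(s^3+24)^3}{s^3+27}.$$
So $j$ is a non-constant function of $s$ in every characteristic.

Suppose that the base field contains a primitive $m$-th root of unity $\zeta$, with $m\ge2$. The symbol algebra $(f,g)_\zeta$ has generators $u,v$ with $u^m=f$, $v^m=g$ and $vu=\zeta uv$. Its class is bimultiplicative and skew-symmetric, and satisfies $(f,-f)_\zeta=0$ and $(f,g)_{\zeta^{-1}}=-(f,g)_\zeta$.

**(2.2) Lemma.** *If $E_s$ is smooth, then $\beta=(x,y)_\zeta$ lies in $\operatorname{Br}(E_s)$, and $\beta(O)=0$.*

*Proof.* On the affine part $x$ and $y$ are units, so $\beta$ is unramified there. From $xyz=-1$ one gets $\beta=(x,y)_\zeta=(y,z)_\zeta=(z,x)_\zeta$, and therefore
$$\beta=(x,-y/x)_\zeta=(y,-z/y)_\zeta=(z,-x/z)_\zeta .$$
In each point at infinity one of the three second entries has the value 1, so it is an $m$-th power in the completed local ring. Hence $\beta$ vanishes over the completion of the function field at that point. It is thus unramified there, with value zero. ∎

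**(2.3)** To find a divisor of degree $m$ on $C_\beta$ I use a variant of Chambers' formula for the Harper operator [Ch]. In the algebra $(x,y)_\zeta$ put $w=-(uv)^{-1}$. As $(uv)^m=(-1)^{m-1}xy$, one has $w^m=z$.

**Lemma.** *The reduced characteristic polynomial of $H=u+v+w$ is $\Phi(T)-(x+y+z)$, where $\Phi$ is monic of degree $m$ with coefficients in the field generated by $\zeta$.*

*Proof.* Adjoin $m$-th roots $u_0$ and $v_0$ of $x$ and $y$. Then $u$ and $v$ are represented by $u_0D$ and $v_0S$, where $D$ and $S$ are constant matrices of size $m$ with $D^m=S^m=1$ and $SD=\zeta DS$. The element $w$ becomes $w_0(DS)^{-1}$, with $u_0v_0w_0=-1$.

For independent variables $u_0,v_0,w_0$ the determinant
$$\det\bigl(T-u_0D-v_0S-w_0(DS)^{-1}\bigr)$$
is a form of degree $m$. Conjugation by $S$ and by $D$ shows that a monomial $T^lu_0^iv_0^jw_0^h$ can only occur if $i\equiv j\equiv h \pmod m$. So either $i=j=h$, or the monomial is one of $u_0^m$, $v_0^m$, $w_0^m$.

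After substituting $u_0v_0w_0=-1$ the terms of the first type make up $\Phi(T)$. To find the others, put two of the three variables equal to zero. By Cayley–Hamilton they are $-u^m$, $-v^m$ and $-w^m$. ∎

On $E_s$ the characteristic polynomial is $\Phi(T)-s$, which has constant coefficients. If it is separable, then $H$ generates a maximal étale subalgebra. The class $\beta$ is then split by every factor of the constant algebra defined by $\Phi(T)-s$. By (1.3) *the torsor $C_\beta$ carries a divisor of degree $m$.*

**(2.4) Proposition.** *Suppose that $m$ is invertible in $k$ and that (a) or (b) holds. Let $\alpha\in\operatorname{Br}(k)$ be cyclic of degree $m$. Then there is an elliptic curve $E$ over $K=k(t)$ with $j(E)\notin k$ which realises $\alpha_K$ in degree $m$.*

*Proof.* I may assume that $m\ge2$. In both cases I use a value $s\in K\setminus k$. Then $E_s$ is smooth and $j(E_s)\notin k$. Also $\Phi(T)-s$ is separable, because $\Phi'\neq0$ and the critical values of $\Phi$ are algebraic over $k$.

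In case (a) one has $\alpha=(a,b)_\zeta$ by Kummer theory. The point $P=(at^m,b)$ lies on $E_s$ for
$$s=at^m+b-\frac1{abt^m},$$
and $\beta(P)=\alpha_K$. The claim follows from (2.2), (2.3) and (1.3).

In case (b) I may assume that $k'=k(\zeta)$ has degree two, with automorphism $\sigma\colon\zeta\mapsto\zeta^{-1}$. Put $K'=k'(t)$. As $m$ is odd, $\alpha=8\alpha_1$ for a class $\alpha_1$ which is cyclic of degree $m$. Over $k'$ write $\alpha_1=(a,b)_\zeta$ with $a\in k'^*$ and $b\in k^*$. This class is invariant under $\sigma$, so it also equals $-(\sigma a,b)_\zeta$. Put $e=a/\sigma a$ and $c=ebt^m$. Symbols $(f,f)_\zeta$ vanish for odd $m$, so over $K'$
$$(c,\sigma c)_\zeta=(eb,e^{-1}b)_\zeta=2(e,b)_\zeta=4\alpha_1 .$$

The point $P=(c,\sigma c)$ lies on $E_s$ for
$$s=(e+e^{-1})bt^m-b^{-2}t^{-2m}\in K\setminus k .$$
Let $E$ be the form of $E_s$ over $K$ obtained by letting $\sigma$ interchange $x$ and $y$. Both $O$ and $P$ are rational points of $E$. The class $\beta\in\operatorname{Br}(E_{K'})$ is invariant, as $(y,x)_{\zeta^{-1}}=(x,y)_\zeta$. Its corestriction $\beta_0\in\operatorname{Br}(E)$ therefore satisfies
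$$\beta_0(O)=0,\qquad \beta_0(P)=8\alpha_1=\alpha_K,\qquad (\beta_0)_{K'}=2\beta .$$

By the last equality and (2.3), the torsor $C_{\beta_0}$ has a divisor of degree $m$ over $K'$, hence one of degree $2m$ over $K$. Its class is killed by $m$, so it contains a torsor under $E[m]$, which is a divisor of degree $m^2$. As $m$ is odd, there is a divisor of degree $m$, and (1.3) applies. ∎

**(2.5)** *Example*: $n=7$. Let $k=\mathbf Q(\zeta)(a,b)$ and $s=a+b-1/(ab)$. The Jacobian of the splitting curve is $Y^2-sXY+Y=X^3$, and the point $P$ is $(X,Y)=(-ab,-a^2b)$. The torsor acquires a point on adjoining a root of
$$T^7+7(1+\zeta)\,T^4+7(\zeta-\zeta^3-\zeta^6)\,T-s .$$
The torsor depends only on $s$, but its embedding in the Severi–Brauer variety of $(a,b)_\zeta$ depends on $P$.

## 3. Algebras of $p$-power degree

**(3.1)** In this Section $k$ has characteristic $p$ and $q=p^r$. I need two theorems of Albert [Al, Ch. VII], see [G–S, Theorems 9.1.1 and 9.1.8].

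i) A Brauer class which is split by $k(y^{1/q})$ has the form $(\eta,y)$ with $\eta\in H^1(k,\mathbf Z/q)$.

ii) Every Brauer class of $p$-power order is cyclic of $p$-power degree.

Furthermore, the absolute Galois group of $k$ has $p$-cohomological dimension at most one. So for a finite separable extension $L/k$ the corestriction $H^1(L,\mathbf Z/q)\to H^1(k,\mathbf Z/q)$ is surjective.

**(3.2) Proposition.** *Let $E$ be an ordinary elliptic curve over $k$. Then $E^{(q)}$ realises in degree $q$ every class which is cyclic of degree $q$.*

*Proof.* The $q$-torsion of $E^{(q)}$ is the product $\Gamma\times\Gamma'$ of the kernels of the $r$-fold Frobenius and the $r$-fold Verschiebung. As $E$ is ordinary, $\Gamma'$ is étale and geometrically cyclic of order $q$. By (1.4) it suffices to write the given class $\alpha=(\chi,b)$ as a cup product of classes in $H^1(k,\Gamma)$ and $H^1(k,\Gamma')$.

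I may assume that $\alpha\ne0$. Using $(\chi,b^p)=(p\chi,b)$ I may then also assume that $b\notin k^p$. In particular $k$ is infinite.

Let $L/k$ be a finite Galois extension, with group $G$, over which $\Gamma'=\mathbf Z/q$ and $\Gamma=\mu_q$. As $\Gamma(L)=0$, the Hochschild–Serre spectral sequence identifies $H^1(k,\Gamma)$ with the invariants of $G$ in $H^1(L,\Gamma)=L^*/L^{*q}$. An element $\sigma\in G$ acts by $y\mapsto\sigma(y)^{n_\sigma}$, for some integer $n_\sigma$ prime to $p$. For a primitive element $\theta$ of $L/k$ the product
$$y=\prod_{\sigma\in G}\bigl(b-\sigma(\theta)^q\bigr)^{n_\sigma}$$
therefore defines a class $\xi\in H^1(k,\Gamma)$. The factors are nonzero, because $b\notin L^p$.

I claim that $\theta$ can be chosen so that $y\notin L^p$. There is a derivation $d$ of $L$ with $db=1$, and
$$\frac{dy}{y}=R(b),\qquad R(T)=\sum_{\sigma\in G}\frac{n_\sigma}{T-\sigma(\theta)^q}.$$
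The rational function $R$ is not zero, as its poles are distinct and have nonzero residues. Replacing $\theta$ by $\theta+c$ with $c\in k$ replaces $R(b)$ by $R(b-c^q)$. This is nonzero for all but finitely many $c$, which proves the claim.

Now $y^{1/q}$ lies in $L(b^{1/q})$ and has degree $q$ over $L$, so $L(y^{1/q})=L(b^{1/q})$. Write $\chi=\operatorname{cor}\chi_1$ with $\chi_1\in H^1(L,\mathbf Z/q)$. The class $(\chi_1,b)$ is split by $L(y^{1/q})$. By i) it equals $\xi_L\cup\eta$ for some $\eta\in H^1(L,\Gamma')$. The projection formula gives
$$\alpha=\operatorname{cor}(\chi_1,b)=\operatorname{cor}(\xi_L\cup\eta)=\xi\cup\operatorname{cor}\eta . \qquad ∎$$

If $E$ is defined over $\mathbf F_p$, then $E^{(q)}=E$. Together with ii) this gives:

**(3.3) Corollary.** *Let $E$ be any ordinary elliptic curve over $\mathbf F_p$. Over every field of characteristic $p$, every Brauer class of $p$-power order is split by a torsor under $E$.*

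## 4. Elliptic normal curves

**(4.1)** Let $\alpha$ be cyclic of degree $n=qm$, and let $\alpha'$ be its component of order dividing $m$. It is a multiple of $q\alpha$, so it is cyclic of degree $m$.

**Lemma.** *Suppose that $E$ realises $\alpha'$ in degree $m$, and that $E$ is ordinary if $q>1$. Then $E^{(q)}$ realises $\alpha$ in degree $n$.*

*Proof.* There is nothing to prove if $q=1$. Otherwise $E^{(q)}$ realises $q\alpha'=q\alpha$ in degree $m$ by (1.1), and $m\alpha$ in degree $q$ by (3.2). Apply (1.2). ∎

**(4.2)** *Proof of the Theorem.* Let $X$ be the Severi–Brauer variety of $A$, and let $\mathcal H$ be the open part of its Hilbert scheme which parametrises elliptic normal curves.

Apply (2.4) to the component $\alpha'$ of the class of $A$. The resulting curve over $k(t)$ has transcendental $j$-invariant, so in positive characteristic it is ordinary. By (4.1) the class of $A$ is realised in degree $n$ over $k(t)$ by a curve with $j\notin k$. A Severi–Brauer variety is determined by its class and its dimension. So there is an open subset $U$ of the affine line and a morphism $U\to\mathcal H$ along which $j$ is not constant.

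Over the algebraic closure $\mathcal H$ is irreducible, and the fibres of $j$ are the orbits of $\operatorname{Aut}X=\operatorname{PGL}_n$. Therefore $\operatorname{Aut}X\times U\to\mathcal H$ is dominant. The group $\operatorname{Aut}X$ is open in the projective space of $A$, so $\mathcal H$ is unirational over $k$.

If $k$ is infinite, it follows that $\mathcal H(k)$ is Zariski dense. If $k$ is finite, then $X=\mathbf P^{n-1}$, and any elliptic curve can be embedded by $|nO|$. ∎

**(4.3)** Ho and Lieblich asked whether every Brauer class is split by a product of genus one curves [H–L]. Over fields containing the $m$-th roots of unity this was known for classes of order $m$ dividing 60 [A–A, Theorem B]. By the Merkurjev–Suslin theorem a class of order $m$ over such a field is a sum of symbols of degree $m$, so the restriction can be dropped.

**Corollary.** *If $k$ contains a primitive $m$-th root of unity, then every class in $\operatorname{Br}(k)$ of order $m$ is split by a product of genus one curves.*

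By [R–S] a single curve does not suffice in general.

## 5. Global function fields

For number fields the following result is proved in [A–A–S], by the fibration method. My proof uses global duality and one auxiliary place, at which the reciprocity law takes care of the obstruction. Arguments of this type are used for the period-index problem, see [C–S].

**(5.1) Theorem.** *Let $k$ be a global field of characteristic $p$. Every Severi–Brauer variety of dimension at least two over $k$ contains an elliptic normal curve.*

*Proof.* Every central simple algebra over a global field is cyclic. By (4.1) it suffices to realise a given class $\alpha\in\operatorname{Br}(k)[m]$ in degree $m$ by an ordinary curve, for $m$ prime to $p$.

Let $\Sigma$ be the finite set of places with $\alpha_v\ne0$. Choose two further places $v_0$ and $v_1$, the latter with a residue field of large order $N$. For each prime $\ell\mid m$ some polynomial $T^2-aT+N$ is irreducible over $\mathbf F_\ell$, because $N$ is the norm of $\ell+1$ elements of $\mathbf F_{\ell^2}$ and at most two of them lie in $\mathbf F_\ell$. As $N$ is large, there is one integer $a$ which works for all $\ell\mid m$, is prime to $p$ and satisfies $a^2<4N$. It is the trace of Frobenius of an elliptic curve $E_1$ over $\mathbf F_N$ [Wa, Theorem 4.1].

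By weak approximation on the Weierstrass coefficients there is an elliptic curve $E$ over $k$ with the following properties:

i) at each $v\in\Sigma$ it is a Tate curve whose parameter is an $m$-th power;

ii) at $v_0$ it is a Tate curve whose parameter is a uniformiser;

iii) at $v_1$ it reduces to $E_1$.

By ii) its $j$-invariant is not constant, so $E$ is ordinary. Put $V=E[m]$. By ii) the inertia group at $v_0$ contains an element acting on $V$ as a transvection $\tau$, whose fixed module and whose module $(\tau-1)V$ both equal $\langle e_1\rangle$, for a point $e_1$ of order $m$. By iii) the Frobenius $g$ at $v_1$ has no eigenvector modulo any $\ell\mid m$. So $e_1$ and $e_2=ge_1$ form a basis of $V$. In this basis $\tau$ and $\tau'=g\tau g^{-1}$ are opposite elementary matrices with invertible off-diagonal entry. They generate $\operatorname{SL}(V)$.

Let $\mathcal G_1$ be the subgroup of the absolute Galois group consisting of the elements which act on $V$ as a power of $\tau$. It acts trivially on $V/\langle e_1\rangle\cong\mathbf Z/m$. A class $\eta\in H^1(k,V)$ therefore induces a homomorphism $\bar\eta\colon\mathcal G_1\to\mathbf Z/m$.

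**Lemma 1.** *If $\bar\eta=0$, then $\eta=0$.*

*Proof.* On the kernel of the action on $V$ the cocycle $\eta$ is a homomorphism. Its image is Galois stable and lies in $\langle e_1\rangle$, hence also in $\langle e_2\rangle$, so it is zero. Thus $\eta$ is a cocycle on the image of the Galois group in $\operatorname{GL}(V)$.

As $\eta(\tau)\in\langle e_1\rangle=(\tau-1)V$, the class is trivial on $\langle\tau\rangle$. It is then trivial on the conjugate group $\langle\tau'\rangle$, so $\eta(\tau')\in\langle e_2\rangle$. The map $(\tau-1,\tau'-1)\colon V\to\langle e_1\rangle\times\langle e_2\rangle$ is surjective. After subtracting a coboundary, $\eta$ therefore vanishes on $\tau$ and $\tau'$, hence on $\operatorname{SL}(V)$. This normal subgroup has no invariants in $V$, so $\eta=0$ by inflation-restriction.

Let $S$ be a finite set containing $\Sigma$ and the places of bad reduction. Define $\operatorname{Ob}$ as in (1.4) with the line bundle $\mathcal O(mO)$, and with the sign for which it equals $\partial\lambda$. For $v\in\Sigma$ one has $V\cong\mu_m\times\mathbf Z/m$ over $k_v$ by i), and $\alpha_v$ is cyclic of degree $m$. So by (1.4) there is a class $\xi_v\in H^1(k_v,V)$ with $\operatorname{Ob}(\xi_v)=\alpha_v$. For the other $v\in S$ I take $\xi_v=0$.

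**Lemma 2.** *There are a place $w\notin S$ and a class $\xi\in H^1(k,V)$, unramified outside $S\cup\{w\}$, which restricts to $\xi_v$ for all $v\in S$.*

*Proof.* Identify $V$ with its dual by the Weil pairing, and $\frac1m\mathbf Z/\mathbf Z$ with $\mathbf Z/m$. For $\eta\in H^1(k,V)$ put
$$\varphi(\eta)=\sum_{v\in S}\operatorname{inv}_v(\xi_v\cup\eta_v)\in\mathbf Z/m .$$
Let $H_S$ be the finite group of classes unramified outside $S$. By Lemma 1 the image of $\mathcal G_1\to\operatorname{Hom}(H_S,\mathbf Z/m)$ has trivial annihilator, so this map is surjective. Choose $\gamma\in\mathcal G_1$ with $\bar\eta(\gamma)=\varphi(\eta)$ for all $\eta\in H_S$.

Take a finite Galois extension of $k$ which splits $V$ and kills $H_S$. By Chebotarev's theorem the image of $\gamma$ in its Galois group is a Frobenius element at some unramified place $w\notin S$.

Suppose that $\eta\in H_{S\cup\{w\}}$ and $\eta_w=0$. Then $\eta\in H_S$ and $\eta(\gamma)\in(\gamma-1)V\subset\langle e_1\rangle$, so $\varphi(\eta)=0$. Thus on $H_{S\cup\{w\}}$ the functional $\varphi$ factors through the restriction to $k_w$. By local duality there is a class $\xi_w\in H^1(k_w,V)$ with
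$$\varphi(\eta)+\operatorname{inv}_w(\xi_w\cup\eta_w)=0\qquad\text{for all }\eta\in H_{S\cup\{w\}} .$$
By the Poitou–Tate sequence [Mi, Theorem I.4.10], a family of local classes at the places of $S\cup\{w\}$ which is orthogonal to $H_{S\cup\{w\}}$ comes from an element of $H_{S\cup\{w\}}$. This element is the required $\xi$.

It remains to compare $\operatorname{Ob}(\xi)$ with $\alpha$. They agree at the places of $S$. At a place $v\notin S\cup\{w\}$ the curve $E$ has good reduction and $\xi$ is unramified. By Lang's theorem and Hensel's lemma the torsor then has a point over $k_v$, so $\operatorname{Ob}(\xi)_v=0=\alpha_v$. Hence $\operatorname{Ob}(\xi)-\alpha$ has at most one nonzero local invariant, the one at $w$. The invariants add up to zero and determine the class, so $\operatorname{Ob}(\xi)=\alpha$. ∎

Together with [A–A–S] this shows that every Brauer class over a global field is split by a curve of genus one.
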